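\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{mainthm}{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[The Gauss degree and the holomorphic Euler characteristic]{Bounding the Gauss degree by the holomorphic Euler characteristic in abelian varieties and tori}
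\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14K12; Secondary 14F17, 14F10, 14G17, 14M25}
\keywords{Subvarieties of abelian varieties, Gauss map, Euler characteristic, Chern numbers, generic vanishing, Cartier operator, maximum likelihood degree}

\begin{abstract}
We determine how small the holomorphic Euler characteristic of a subvariety of a complex abelian variety can be in comparison with its topological one. For a smooth subvariety $X$ of dimension $n$ we show that $(-1)^n\chi_{\rm top}(X)\le (n+1)!\,\chi(\omega_X)$, and the constant is optimal for every $n$. The inequality extends to singular subvarieties and to their generically finite covers, with the degree of the conormal Gauss map on the left. This gives Riemann--Hurwitz type bounds for the degrees of such covers. We also prove an optimal analogue for subvarieties of tori, which bounds the maximum likelihood degree. The proofs go by reduction modulo $p$ and use the Cartier operator.
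\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth subvariety of dimension $n\ge1$ of a complex abelian variety. By generic vanishing \cite{GL,PS,KW}, every term on the right hand side of
\begin{equation}\label{eq:hodge}
(-1)^n\chi_{\rm top}(X)=\sum_{q=0}^n(-1)^{n-q}\chi(\Omega_X^q)
\end{equation}
is nonnegative. The two outer terms are equal to $\chi(\omega_X)$, which is therefore at most half of the sum. This paper is about the opposite problem: how small a part of the sum can $\chi(\omega_X)$ be? For a smooth theta divisor the terms are the Eulerian numbers (see \cite{LS}), and the part in question is
$$
1/(n+1)!.
$$
We show that it is never smaller, whatever the codimension of $X$. For $n\le3$ this follows from the positivity of Schur polynomials, but for $n=4$ it already does not, see Section \ref{sec:chern}. For general $n$ we know of no earlier positive lower bound depending on $n$ alone.

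\subsection{}\label{sec:setup}
Our result allows singularities and covers. Let $A$ be a complex abelian variety of dimension $g$ with Lie algebra $V$, so that $V^*$ is the space of holomorphic one-forms on $A$. Let $Y$ be a smooth irreducible projective variety of dimension $n\ge1$, and let
$$
a:Y\to A
$$
be a morphism which is generically finite onto its image $X$. Write $Y^\circ$ for the dense open subset of $Y$ on which the differential of $a$ is injective, and put
\begin{equation}\label{eq:Lambda}
\Lambda:=\{(y,\xi)\in Y^\circ\times V^*\mid (a^*\xi)(y)=0\}.
\end{equation}
This is a vector bundle of rank $g-n$ over $Y^\circ$, so it is irreducible of dimension $g$. The \emph{Gauss degree} $\delta(a)$ is the degree of the projection $\Lambda\to V^*$, taken to be zero if the projection is not dominant. In other words, $\delta(a)$ is the number of zeros of $a^*\xi$ in $Y^\circ$ for general $\xi$. These zeros are nondegenerate, by generic smoothness.

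\begin{mainthm}\label{thm:abelian}
For $a:Y\to A$ as above, one has
\begin{equation}\label{eq:main}
\delta(a)\le (n+1)!\cdot\chi(Y,\omega_Y).
\end{equation}
\end{mainthm}

Equality holds when $Y$ is a smooth ample divisor in $A$, since then $\delta(a)=Y^{n+1}$ and $\chi(\omega_Y)=Y^{n+1}/(n+1)!$. Pulling back a smooth theta divisor by isogenies, one sees that (\ref{eq:main}) is attained for every $n$ and every positive value of $\chi(\omega_Y)$.

\begin{rem}\label{rem:shrink}
Replacing $Y^\circ$ by a smaller dense open set removes from $\Lambda$ a subset of dimension less than $g$, and does not change $\delta(a)$. Hence
\begin{equation}\label{eq:mult}
\delta(a)=\deg(Y/X)\cdot\delta(X),
\end{equation}
where $\delta(X)$ is the degree of the conormal Gauss map of $X$, as in \cite{FK,Wei,CK}.
\end{rem}

\begin{rem}
The zeros outside $Y^\circ$ have to be left out of the count. If $Y$ is a double cover of an abelian surface branched along a smooth ample curve, then a general one-form has $8\chi(\omega_Y)$ zeros, all of them on the ramification curve.
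\end{rem}

\subsection{}\label{sec:earlier}
The positivity of each side of (\ref{eq:main}) has been studied separately. Green and Lazarsfeld \cite{GL} proved that $\chi(\omega_Y)\ge0$. Ein and Lazarsfeld \cite{EL} proved that $\chi(\omega_Y)>0$ when $X$ is of general type, that is, when $X$ is not stable under translation by a positive-dimensional abelian subvariety. Pareschi and Popa \cite{PP} bounded $\chi(\omega_Y)$ from below in terms of the irregularity, when $Y$ has no irregular fibrations.

On the other side, Franecki and Kapranov \cite{FK} expressed the Euler characteristic of any perverse sheaf on $A$ as a sum of Gauss degrees. Weissauer \cite{Wei} showed that $\delta(X)>0$ exactly when $X$ is of general type. Thus, for $Y$ a resolution of $X$, the two sides of (\ref{eq:main}) were known to vanish simultaneously. Theorem \ref{thm:abelian} is the optimal quantitative form of one of these two implications.

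\subsection{}
In Section \ref{sec:link} we derive two consequences. The first is an inequality between the Chern numbers of varieties with globally generated cotangent bundle (Corollary \ref{cor:chern}). The second says that $\chi(\omega_Y)$ grows at least linearly with the degree of $Y$ over $X$ when $X$ is of general type (Corollary \ref{cor:cover}). For topological Euler characteristics, an inequality of Riemann--Hurwitz type was recently obtained by Arapura, Mese and Patel \cite{AMP}. We also explain in what sense (\ref{eq:main}) is a global relative of Durfee's problem on Milnor numbers. We have not seen (\ref{eq:main}) itself stated as a conjecture.

\subsection{}\label{sec:method}
The idea of the proof is as follows. Modulo a large prime $p$, the $p^{-1}$-linear maps from a general line bundle in $\Pic^0(A)$ to $a_*\omega_Y$ form a space of dimension at most $p^g\chi(\omega_Y)$. We produce about $p^g\delta(a)/(n+1)!$ independent such maps by composing the Cartier operator with differential operators. The factor $1/(n+1)!$ is the volume of the set of exponents that we can use, which is the product of a simplex and a cube. The independence is proved in Section \ref{sec:charp}, and the differential operators are constructed in Section \ref{sec:abelian}.

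Reduction modulo $p$ was applied to the cohomology of topologically trivial line bundles by Pink and Roessler \cite{PR}, and Cartier operators are basic to the generic vanishing theory of Hacon and Patakfalvi \cite{HP}. The interplay of differential operators with $p^{-1}$-linear maps is familiar from test ideals, see \cite{BMS}. Our use of a filtered $\cD$-module and of its Rees module over $\Sym V$ follows Popa and Schnell \cite{PS}, although we need no Hodge modules. For a related count in a local setting, see Section \ref{sec:durfee}.

\subsection{The analogue for tori}\label{sec:intro:toric}
Let $Y$ again be a smooth irreducible complex projective variety of dimension $n\ge1$. Let $x_1,\ldots,x_g$ be nonzero rational functions on $Y$, let $B$ be the reduced divisor formed by their zeros and poles, and put $Y_0=Y\setminus B$. Suppose that
$$
a=(x_1,\ldots,x_g):Y_0\to(\CC^\times)^g
$$
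is proper and generically finite onto its image. Define $\delta(a)$ as in Section \ref{sec:setup}, with $V^*$ the space of invariant one-forms on the torus. If $a$ is birational onto its image, then $\delta(a)$ is the maximum likelihood degree of the image, see \cite{Huh}.

For $t\in\RR^g$ put $D_t=\sum_l t_l\Div(x_l)$. The function $t\mapsto h^0(Y,\omega_Y(\lceil D_t\rceil))$ is piecewise constant and $\ZZ^g$-periodic, and we write
$$
\chi(a):=\int_{[0,1]^g}h^0\bigl(Y,\omega_Y(\lceil D_t\rceil)\bigr)\,dt
$$
for its mean value. When $B$ has simple normal crossings, the integrand is the dimension of the space of rational $n$-forms $w$ for which $x^tw$ is square integrable.

\begin{mainthm}\label{thm:toric}
For $a:Y_0\to(\CC^\times)^g$ as above, one has
$$
\delta(a)\le(n+1)!\cdot\chi(a).
$$
\end{mainthm}

This has the shape of Kouchnirenko's bound \cite{Kou} for hypersurfaces, with $\chi(a)$ in place of the volume of the Newton polytope, but it holds in any codimension. The constant is again optimal, see Remark \ref{rem:hyperplane}. Theorem \ref{thm:toric} is the easier of our two results and we prove it first, in Section \ref{sec:toric}.

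\section{Link with Chern numbers, covers and singularities}\label{sec:link}

In this section we assume Theorem \ref{thm:abelian}. The later sections do not depend on this one.

\begin{cor}\label{cor:chern}
Let $Y$ be a smooth irreducible complex projective variety of dimension $n\ge1$ such that $\Omega^1_Y$ is globally generated. Then
$$
(-1)^n\chi_{\rm top}(Y)\le(n+1)!\cdot\chi(\omega_Y).
$$
\end{cor}

\begin{proof}
The Albanese map $a$ has injective differential everywhere, so $Y^\circ=Y$. A general one-form has $\delta(a)$ zeros, all nondegenerate. Hence $\delta(a)=c_n(\Omega_Y^1)=(-1)^n\chi_{\rm top}(Y)$.
\end{proof}

\subsection{}\label{sec:chern}
Write $c_i$ for $c_i(\Omega^1_Y)$. By Riemann--Roch, the difference $(n+1)!\,\chi(\omega_Y)-c_n$ is equal, for $n=1,2,3,4$ respectively, to
$$
0,\qquad \tfrac12(c_1^2-c_2),\qquad c_1c_2-c_3,\qquad
\tfrac16(-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-7c_4).
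$$
The second and third expressions are positive multiples of Schur polynomials, so they are nonnegative for every globally generated vector bundle, see \cite{FL}. The fourth is negative for the bundle $H\oplus\cO^{3}$ with $H$ very ample. So Corollary \ref{cor:chern} uses that the bundle is the cotangent bundle, and not only that it is globally generated.

\begin{cor}\label{cor:cover}
Let $a:Y\to A$ and $X$ be as in Section \ref{sec:setup}, and let $e$ be the degree of $Y$ over $X$.
\begin{enumerate}
\item If $X$ is of general type, then $e\le(n+1)!\cdot\chi(\omega_Y)$.
\item If $X$ is a smooth ample divisor, then $\chi(\omega_Y)\ge e\cdot\chi(\omega_X)$.
\end{enumerate}
\end{cor}

\begin{proof}
By (\ref{eq:main}) and (\ref{eq:mult}) we have $e\,\delta(X)\le(n+1)!\,\chi(\omega_Y)$. In the first case $\delta(X)\ge1$ by \cite{Wei}. In the second case $\delta(X)=(n+1)!\,\chi(\omega_X)$.
\end{proof}

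No condition is imposed on the ramification in Corollary \ref{cor:cover}, and \'etale covers give equality in (2).

\subsection{}\label{sec:durfee}
Suppose that $n\ge2$, that $X$ is an ample divisor with isolated singularities, and that $Y$ is a resolution of $X$. For a singular point, write $p_g$ for the geometric genus, $\mu$ for the Milnor number, and $\mu'$ for the Milnor number of a general hyperplane section. By Teissier \cite{Tei}, the Jacobian ideal has multiplicity $\mu+\mu'$ on $X$. Summing over the singular points, one has
$$
\delta(X)=X^{n+1}-\sum(\mu+\mu'),\qquad
\chi(\omega_Y)=\frac{X^{n+1}}{(n+1)!}-\sum p_g .
$$
In this special case (\ref{eq:main}) thus reads $(n+1)!\sum p_g\le\sum(\mu+\mu')$. Durfee's problem \cite{Dur}, in its form for hypersurfaces of any dimension, asks for the stronger local bound $(n+1)!\,p_g\le\mu$. As reported in \cite{Yau}, Du has proposed a proof of that bound which compares a polar intersection number with a count of Frobenius coefficients. We claim nothing new about the local problem, and we do not use it.

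\section{Some independent maps in characteristic $p$}\label{sec:charp}

In this section we prove the lower bound which is common to both theorems (Proposition \ref{prop:indep}).

\subsection{}\label{sec:operators}
Let $k$ be an algebraically closed field, for the moment of any characteristic. Let $G$ be an abelian variety or a torus over $k$, of dimension $g$ and with Lie algebra $V$. Fix a basis $v_1,\ldots,v_g$ of $V$, with dual basis $\xi_1,\ldots,\xi_g$. Let $L$ be a line bundle on $G$ with an integrable connection $\nabla$. The operators $\nabla_l:=\nabla_{v_l}$ commute, and we write $\nabla^b=\prod_l\nabla_l^{b_l}$ for $b\in\NN^g$.

Let $Y$ be a smooth irreducible variety of dimension $n$, with $1\le n<g$. Let $a:Y\to G$ be a morphism whose differential is generically injective, and let $X$ be the closure of its image. The extension $k(Y)/k(X)$ is then finite and separable. Write $\cL$ for the stalk of $L$ at the generic point of $X$.

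An \emph{operator of order at most $m$} with values in $q$-forms is an expression
$$
T=\sum_{|b|\le m}w_b\nabla^b,
$$
whose coefficients $w_b$ are rational sections of $\Omega_Y^q\otimes a^*L^{-1}$. It sends $\varphi\in\cL$ to the rational $q$-form $T(\varphi)=\sum_b w_b\cdot a^*(\nabla^b\varphi)$. The compositions $T\circ\nabla^b$ and $d\circ T$ are again operators, the latter by the Leibniz rule. Unless we say otherwise, $q=n$.

Let $N$ be the quotient of $V\otimes_kk(Y)$ by the image of the tangent space of $Y$ at its generic point. The \emph{normal symbol} of $T$ is
$$
\sigma_m(T):=\sum_{|b|=m}w_b\,v^b,
$$
with $v^b$ taken in $\Sym^mN$.

\subsection{}\label{sec:frame}
A \emph{frame} of size $\delta\ge1$ and order $\kappa\ge0$ consists of points $y_1,\ldots,y_\delta$ of $Y$ and operators $s_1,\ldots,s_\delta$ of order at most $\kappa$, with coefficients regular at these points, such that:
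\begin{itemize}
\item[(F1)] the forms $a^*\xi_1,\ldots,a^*\xi_n$ are a basis of $\Omega^1_Y$ at each $y_j$;
\item[(F2)] the functions $\gamma_1,\ldots,\gamma_n$ defined by $a^*\xi_{n+1}=-\sum_{l\le n}\gamma_l\,a^*\xi_l$ are a regular system of parameters at each $y_j$;
\item[(F3)] if $u_i$ is the coefficient of $\nabla_{n+1}^\kappa$ in $s_i$, then the matrix $(u_i(y_j))_{i,j}$ is invertible.
\end{itemize}
In (F3) one may use any trivializations of $\omega_Y\otimes a^*L^{-1}$ at the points $y_j$.

By (F1), the vectors $v_{n+1},\ldots,v_g$ form a basis of $N$, and we regard normal symbols as polynomials in these $g-n$ variables. Applying the differential of $a$ to the vector fields dual to $a^*\xi_1,\ldots,a^*\xi_n$, we find in $N$ that
\begin{equation}\label{eq:relation}
v_l\equiv\gamma_l\,v_{n+1}\pmod{v_{n+2},\ldots,v_g}\qquad\mbox{for }1\le l\le n.
\end{equation}

\subsection{}\label{sec:cartier}
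Suppose now that $k$ has characteristic $p>0$, and let $C$ be the Cartier operator on rational $n$-forms on $Y$, see \cite[Section 1.3]{BK}. It is additive and nonzero, it satisfies $C(u^pw)=u\,C(w)$ for $u\in k(Y)$, it kills exact forms, and it preserves regularity on any open set.

For an operator $T$, the map $\Phi=C\circ T$ is $p^{-1}$-linear, meaning that it is additive and that $\Phi(u^p\varphi)=a^*u\cdot\Phi(\varphi)$ for $u\in\cO_{G,X}$. Such maps form a $k$-vector space, with scalars acting on the values.

\begin{prop}\label{prop:indep}
Consider a frame of size $\delta$ and order $\kappa<p$. Let $I_p$ be the set of $b\in\NN^g$ with
$$
b_1+\ldots+b_{n+1}\le p-1-\kappa\qquad\mbox{and}\qquad b_{n+2},\ldots,b_g\le p-1.
$$
Then the maps $C\circ s_i\circ\nabla^b$, for $1\le i\le\delta$ and $b\in I_p$, are linearly independent over $k$.
\end{prop}

For fixed $\kappa$ and $p\to\infty$ one has
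\begin{equation}\label{eq:count}
\#I_p=\binom{p-\kappa+n}{n+1}p^{g-n-1}=\frac{p^g}{(n+1)!}+O(p^{g-1}).
\end{equation}
The proposition rests on two lemmas, both stated in the presence of a frame.

\begin{lem}\label{lem:nonzero}
Let $T$ be an operator of order at most $m$. Suppose that $\sigma_m(T)$ has a nonzero coefficient at a monomial $v^c=v_{n+1}^{c_{n+1}}\cdots v_g^{c_g}$ with all $c_l<p$. Then $C\circ T\ne0$.
\end{lem}

\begin{proof}
Call this coefficient $w$, and let $\mathfrak m$ be the maximal ideal of $\cO_{G,X}$. The variety $X$ is generically smooth, and $v_{n+1},\ldots,v_g$ is a basis of its normal space at the generic point. So there are $z_{n+1},\ldots,z_g\in\mathfrak m$ such that the matrix $(v_l(z_{l'}))_{l,l'>n}$ is the identity modulo $\mathfrak m$.

Let $\varphi\in\cL$, and note that $|c|=m$. By the Leibniz rule, $\nabla^b(z^c\varphi)$ lies in $\mathfrak m\cL$ when $|b|<m$. When $|b|=m$, the only terms that survive modulo $\mathfrak m\cL$ are those in which each of the $m$ factors of $z^c$ is differentiated exactly once. Their sum depends only on the image of $v^b$ in $\Sym^mN$, and it is $c!\,\varphi$ times the coefficient of $v^c$ in this image. Hence
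$$
T(z^c\varphi)=c!\cdot w\cdot a^*\varphi ,
$$
where $c!=\prod_lc_l!$ is nonzero in $k$.

Take for $\varphi$ a generator of $\cL$, and put $w'=w\cdot a^*\varphi\neq0$. If $C\circ T=0$, then $C(uw')=0$ for all $u\in k(X)$. Since $k(Y)/k(X)$ is separable, $k(Y)$ is spanned by $k(X)$ over $k(Y)^p$. It follows that $C$ vanishes on all rational $n$-forms, a contradiction.
\end{proof}

\begin{lem}\label{lem:gamma}
Let $w_1,\ldots,w_\delta$ be rational sections of a line bundle on $Y$, regular at the points $y_j$, such that $(w_i(y_j))_{i,j}$ is invertible. If polynomials $h_i$ over $k$ in $n$ variables satisfy $\sum_ih_i(\gamma_1,\ldots,\gamma_n)\,w_i=0$, then all $h_i$ are zero.
\end{lem}

\begin{proof}
By (F2), the completed local ring at each $y_j$ is identified with $k[[Z_1,\ldots,Z_n]]$ by sending $\gamma_l$ to $Z_l$. Let $w_{ij}(Z)$ be the expansion of $w_i$ at $y_j$ in a local trivialization. Then $\sum_ih_i(Z)w_{ij}(Z)=0$ for all $j$. The matrix $(w_{ij}(Z))$ is invertible because it is so at $Z=0$.
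\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:indep}]
A nontrivial linear combination of the given maps has the form $C\circ T$, where
$$
T=\sum_{i,b}\lambda_{i,b}\;s_i\circ\nabla^b
$$
and the $\lambda_{i,b}\in k$ are not all zero. Let $m'$ be the largest value of $|b|$ that occurs with a nonzero coefficient, and put $m=\kappa+m'$. Then $T$ has order at most $m$, and
\begin{equation}\label{eq:symbol}
\sigma_m(T)=\sum_{i}\sum_{|b|=m'}\lambda_{i,b}\,\sigma_\kappa(s_i)\,v^b.
\end{equation}
Let $w_i$ be the coefficient of $v_{n+1}^\kappa$ in $\sigma_\kappa(s_i)$. By (\ref{eq:relation}), and since the $\gamma_l$ vanish at $y_j$, the section $w_i$ is regular at $y_j$ with $w_i(y_j)=u_i(y_j)$. So Lemma \ref{lem:gamma} applies to $w_1,\ldots,w_\delta$, by (F3).

Write $b''$ for $(b_{n+2},\ldots,b_g)$. Among the terms of (\ref{eq:symbol}) with $\lambda_{i,b}\ne0$, choose one for which $|b''|$ is minimal, and let $\beta=(\beta_{n+2},\ldots,\beta_g)$ be its $b''$. Consider the monomial
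$$
v^c:=v_{n+1}^{\,m-|\beta|}\,v_{n+2}^{\beta_{n+2}}\cdots v_g^{\beta_g}.
$$
For the chosen term we have $m-|\beta|=\kappa+b_1+\ldots+b_{n+1}$. So all exponents of $v^c$ are less than $p$, by the definition of $I_p$.

A term of (\ref{eq:symbol}) can contribute to $v^c$ only if $b''\le\beta$ in each coordinate, and then $b''=\beta$ by minimality. By (\ref{eq:relation}), the coefficient of $v^c$ in $\sigma_m(T)$ is therefore
$$
\sum_i\ \sum_{|b|=m',\ b''=\beta}\lambda_{i,b}\,\gamma_1^{b_1}\cdots\gamma_n^{b_n}\,w_i .
$$
In the inner sum, $b$ is determined by $b_1,\ldots,b_n$. Hence this coefficient is nonzero by Lemma \ref{lem:gamma}, and $C\circ T\ne0$ by Lemma \ref{lem:nonzero}.
\end{proof}

Conditions (F1) and (F2) are easy to arrange over $\CC$.

\begin{lem}\label{lem:basis}
Let $k=\CC$. Let $\xi\in V^*$, and let $y_1,\ldots,y_\delta$, with $\delta\ge1$, be nondegenerate zeros of $a^*\xi$ at which the differential of $a$ is injective. Then $V^*$ has a basis with $\xi_{n+1}=\xi$ for which {\rm(F1)} and {\rm(F2)} hold.
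\end{lem}

\begin{proof}
The space $V^*$ maps onto the cotangent space at each $y_j$, so general $\xi_1,\ldots,\xi_n$ satisfy (F1). The form $\xi$ is nonzero and $a^*\xi$ vanishes at $y_1$, so $\xi_1,\ldots,\xi_n,\xi$ are independent and extend to a basis. Condition (F2) says precisely that the $y_j$ are nondegenerate zeros of $a^*\xi$.
\end{proof}

\subsection{}\label{sec:spread}
A frame over $\CC$ involves finitely many data. Together with $G$, $Y$, $a$, $L$, $\nabla$ and the basis of $V$, it is defined over a finitely generated subring $R$ of $\CC$. Conditions (F1) to (F3) ask that finitely many elements vanish and that finitely many determinants be invertible. So, after inverting one nonzero element of $R$, every homomorphism from $R$ to an algebraically closed field yields a situation as in Section \ref{sec:operators}, with a frame of the same size and order. Such homomorphisms exist in all large characteristics.

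\section{The toric case}\label{sec:toric}

Since a torus is affine, we can work here with a frame of order zero, for the trivial line bundle with the trivial connection.

\begin{proof}[Proof of Theorem \ref{thm:toric}]
We may assume that $\delta:=\delta(a)$ is positive, and then $n<g$. Let $X$ be the image of $a$, and choose a smooth dense open subset of $X$ over which $a$ is finite \'etale. For general $\xi$, the form $a^*\xi$ has $\delta$ nondegenerate zeros $y_1,\ldots,y_\delta$ over this subset. Choose a basis of $V^*$ by Lemma \ref{lem:basis}.

The sheaf $a_*\omega_{Y_0}$ is coherent. Evaluation maps it onto the direct sum of the fibres of $\omega_Y$ at the points $y_j$, because $a$ is finite over a neighbourhood of their images. As the torus is affine, there are $u_1,\ldots,u_\delta\in H^0(Y_0,\omega_Y)$ with $(u_i(y_j))_{i,j}$ invertible. These form a frame of order zero. Fix an integer $c\ge0$ such that all $u_i$ lie in $H^0(Y,\omega_Y(cB))$.

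The divisors $\lceil D_t+\varepsilon B\rceil$, for $t\in[-1,0]^g$ and $0\le\varepsilon\le1$, form a finite set. Spread out as in Section \ref{sec:spread}, including $Y$, the components of $B$, and the sections $u_i$ of $\omega_Y(cB)$. After localizing $R$ we may assume that $h^0(\omega_Y(E))$ is the same on all fibres, for each $E$ in this finite set. Specialize to an algebraically closed field $k$ of large characteristic $p>c$.

A $p^{-1}$-linear map on $\cL$ is determined by its values on the monomials $x^m$ with $m\in\{0,\ldots,p-1\}^g$, since these generate $\cL$ over its subring of $p$-th powers. Put
$$
E_m:=\lceil D_{-m/p}+(c/p)B\rceil .
$$
The function $\nabla^bx^m$ is a constant multiple of $x^m$, and $u_ix^m$ is a section of $\omega_Y(cB-D_m)\subset\omega_Y(pE_m)$. Hence $C(u_i\nabla^bx^m)$ is a section of $\omega_Y(E_m)$. Proposition \ref{prop:indep} now gives
\begin{equation}\label{eq:toric}
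\delta\cdot\#I_p\le\sum_{m}h^0\bigl(Y,\omega_Y(E_m)\bigr),
\end{equation}
where the right hand side may be computed over $\CC$.

The coefficient of a component of $B$ in $D_t$ is a nonzero linear form in $t$. Thus $E_m=\lceil D_{-m/p}\rceil$ for all but $O(p^{g-1})$ values of $m$. After division by $p^g$, the right hand side of (\ref{eq:toric}) is therefore, up to $O(1/p)$, a Riemann sum for the integral of $h^0(\omega_Y(\lceil D_t\rceil))$ over $[-1,0]^g$. This integral equals $\chi(a)$ by periodicity. Letting $p\to\infty$ and using (\ref{eq:count}), we obtain $\delta/(n+1)!\le\chi(a)$.
\end{proof}

\begin{rem}\label{rem:hyperplane}
Consider the hyperplane $x_1+\ldots+x_{n+1}=1$ in $(\CC^\times)^{n+1}$, with $Y=\PP^n$. Here $\delta(a)=1$. For $t\in(0,1)^{n+1}$, the line bundle $\omega_Y(\lceil D_t\rceil)$ has degree $-\lfloor t_1+\ldots+t_{n+1}\rfloor$. So $\chi(a)=1/(n+1)!$, and equality holds in Theorem \ref{thm:toric}.
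\end{rem}

\section{The abelian case}\label{sec:abelian}

In this final section we prove Theorem \ref{thm:abelian}. There are in general too few global $n$-forms to build a frame of order zero. We use instead operators of higher order which are regular only locally, and which agree up to exact terms. The Cartier operator does not see the difference.

\begin{prop}\label{prop:lift}
Let $a:Y\to A$ and $X$ be as in Section \ref{sec:setup}, and suppose that $\delta:=\delta(a)$ is positive. Let $L$ be a line bundle on $A$ with an integrable connection. Then, for a suitable basis of $V$, there are a frame $(y_j,s_i)$ of size $\delta$, finitely many open subsets $U_\nu$ of $A$ which cover $X$, and operators $r_{i,\nu}$ with values in $(n-1)$-forms, such that the coefficients of
$$
s_i+d\circ r_{i,\nu}
$$
are regular on $a^{-1}(U_\nu)$ for all $i$ and $\nu$.
\end{prop}

We use the following standard facts on algebraic $\cD$-modules, see \cite[Chapters 1--3]{HTT}. Direct images and submodules of holonomic modules are holonomic. For a good filtration on a holonomic module on a smooth variety of dimension $g$, the associated graded module is a coherent sheaf on the cotangent bundle whose support has dimension at most $g$.

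\begin{proof}
Put $S=\Sym V$, which is the coordinate ring of $V^*$, and let $K$ be its fraction field. The invariant vector fields give $\cD_A=\cO_A\otimes_\CC S$ and $T^*A=A\times V^*$. Put $\cW=\omega_Y\otimes a^*L^{-1}$ and $\cF=a_*\cW$. The sections of the right $\cD_A$-module $\cF\otimes_{\cO_A}\cD_A=\cF\otimes_\CC S$ are the operators with regular coefficients, and $\cD_A$ acts on them by composition.

Choose an affine open subset $U$ of $A$ such that $X\cap U$ is smooth and nonempty, and such that $Y_1:=a^{-1}(U)$ is finite \'etale over $X\cap U$. By Remark \ref{rem:shrink} we may replace $\Lambda$ by its part over $Y_1$. Let $\cN$ be the quotient of $(\cF\otimes\cD_A)|_U$ by the operators $d\circ r$, where $r$ has values in $(n-1)$-forms and has regular coefficients. By the de Rham description of direct images,
$$
\cN=a_*\bigl(\cW\otimes_{\cD_{Y_1}}\cD_{Y_1\to U}\bigr)
$$
is the direct image of the right $\cD$-module $\cW|_{Y_1}$, so it is holonomic. The map $Y_1\to U$ is a finite \'etale map followed by a closed embedding. Hence, for the filtration by order, the normal symbol identifies $\gr\cN$ with the direct image under $\Lambda\to U\times V^*$ of the pullback $\cW_\Lambda$ of $\cW$.

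Let $\iota:U\to A$ be the inclusion, and let $\cM$ be the image of
$$
\cF\otimes_{\cO_A}\cD_A\to\iota_*\cN .
$$
This is a holonomic $\cD_A$-module with $\cM|_U=\cN$. The images $\cM_m$ of the operators of order at most $m$ form a good filtration. So $\gr\cM$ is a coherent sheaf on $A\times V^*$ with support of dimension at most $g$, and its restriction to the generic fibre $A_K$ of $A\times V^*\to V^*$ has finite support. Since $A$ is proper, the graded $S$-modules
$$
H^q:=\bigoplus_mH^q(A,\cM_m/\cM_{m-1})
$$
are finitely generated. By flat base change, $H^1\otimes_SK=0$, and the restriction map
\begin{equation}\label{eq:restriction}
H^0\otimes_SK\to H^0(\Lambda_K,\cW_\Lambda)
\end{equation}
is surjective. Here $\Lambda_K$ is the generic fibre of $\Lambda\to V^*$, so the target has dimension $\delta$ over $K$.

Next we lift symbols to sections. Put $P^q=\bigoplus_mH^q(A,\cM_m)$. This is a graded module over $S[\hbar]$, where $\hbar$ has degree one and acts through the inclusions $\cM_{m-1}\subset\cM_m$. There is an exact sequence
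$$
P^0\to H^0\to P^1\xrightarrow{\ \hbar\ }P^1\to H^1 .
$$
The module $P^1/\hbar P^1$ embeds in $H^1$, so it is a finitely generated torsion $S$-module. As $P^1$ vanishes in negative degrees, it is finitely generated over $S[\hbar]$, by the graded Nakayama lemma. By the ordinary Nakayama lemma, its localization at the prime ideal $(\hbar)$ is zero. Localizing the sequence at this prime, we see that the image of $P^0$ spans $H^0\otimes_SK$ over $K$.

Together with (\ref{eq:restriction}), this gives global sections $\bar s_i$ of $\cM_{m_i}$, for $1\le i\le\delta$, whose symbols form a basis of $H^0(\Lambda_K,\cW_\Lambda)$. After multiplying them by powers of a nonzero vector of $V$, we may assume that all $m_i$ have the same value $\kappa$.

Let $\xi\in V^*$ be general. Then $a^*\xi$ has $\delta$ nondegenerate zeros $y_1,\ldots,y_\delta$ in $Y_1$, and the values of the $\delta$ symbols at the points $(y_j,\xi)$ form an invertible matrix. Choose a basis by Lemma \ref{lem:basis}. On the affine set $U$, the section $\bar s_i$ is represented by an operator $s_i$ of order at most $\kappa$ with coefficients regular on $Y_1$. Since $\xi=\xi_{n+1}$, the value of its symbol at $(y_j,\xi)$ is the value at $y_j$ of its coefficient of $\nabla_{n+1}^\kappa$. So (F3) holds, and we have a frame.

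Finally, cover $X$ by finitely many affine open subsets $U_\nu$ of $A$ which meet $X$. On $U_\nu$, the section $\bar s_i$ is represented by an operator with regular coefficients. On the affine set $U\cap U_\nu$, this operator has the same class in $\cN$ as $s_i$. It is therefore of the form $s_i+d\circ r_{i,\nu}$.
\end{proof}

The upper bound comes from the next lemma. We write $F$ for the absolute Frobenius morphism.

\begin{lem}\label{lem:upper}
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field of characteristic $p>0$. Let $\cF$ be a coherent sheaf on $A$ and let $h$ be an integer such that $h^0(\cF\otimes Q^{-1})\le h$ for all $Q$ in a dense open subset $\cG$ of $\Pic^0(A)$. Then, for all $L$ in a dense open subset of $\Pic^0(A)$, one has
$$
\dim\Hom_{\cO_A}(F_*L,\cF)\le p^gh.
$$
\end{lem}

\begin{proof}
The relative Frobenius $A\to A^{(p)}$ is an isogeny of degree $p^g$, so the direct image of $\cO_A$ under it is a translation invariant vector bundle of rank $p^g$. Any translation invariant vector bundle on an abelian variety is an iterated extension of algebraically trivial line bundles, see \cite[Theorem 4.17]{Muk}. The projection $A^{(p)}\to A$ is an isomorphism of schemes which preserves algebraic triviality. So $F_*\cO_A$ has a filtration with quotients $Q_1,\ldots,Q_{p^g}$ in $\Pic^0(A)$.

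If $L=L_1^{\otimes p}=F^*L_1$ with $L_1\in\Pic^0(A)$, then $F_*L=L_1\otimes F_*\cO_A$, and hence
$$
\dim\Hom(F_*L,\cF)\le\sum_{i=1}^{p^g}h^0\bigl(\cF\otimes(L_1\otimes Q_i)^{-1}\bigr).
$$
The $L_1$ for which all $L_1\otimes Q_i$ lie in $\cG$ form a dense open set. Its image under multiplication by $p$ is again dense and open.
\end{proof}

We also need the generic vanishing theorem, in the following form: for $a:Y\to A$ as in Section \ref{sec:setup} and for general $Q\in\Pic^0(A)$, one has
\begin{equation}\label{eq:GV}
H^q(Y,\omega_Y\otimes a^*Q^{-1})=0\qquad\mbox{for all }q>0.
\end{equation}
See \cite{GL}, and see \cite{EL,Hac} for maps other than the Albanese map.

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Write $\delta=\delta(a)$ and $\chi=\chi(\omega_Y)$. The Euler characteristic is unchanged by twisting with $\Pic^0$, so (\ref{eq:GV}) gives $\chi\ge0$. We may therefore assume that $\delta>0$.

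The open set of Lemma \ref{lem:upper} depends on $p$, so we start from a generic line bundle. Choose a finitely generated subring $R_0\subset\CC$ over which $A$ extends to a projective abelian scheme, $Y$ to a smooth projective scheme with geometrically irreducible fibres, and $a$ to a morphism. Let $\widehat A$ be the dual abelian scheme over $R_0$. The set $\cG\subset\widehat A$ where (\ref{eq:GV}) holds is open by semicontinuity, and it is nonempty. At its points one has $h^0(a_*\omega_Y\otimes Q^{-1})=\chi$.

Let $L$ be a complex point of $\widehat A$, over the inclusion $R_0\subset\CC$, which lies over the generic point of $\widehat A$. Being algebraically trivial, $L$ carries an integrable connection. Apply Proposition \ref{prop:lift}, and let $\kappa$ be the order of the frame. Spread out as in Section \ref{sec:spread}, over a ring $R\supset R_0$. Include the sets $U_\nu$ and the operators $r_{i,\nu}$, so that the conclusion of Proposition \ref{prop:lift} holds for every specialization of $R$. The morphism $\Spec R\to\widehat A$ given by $L$ is dominant. By Chevalley's theorem, its image contains a dense open subset $\cU$ of $\widehat A$.

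For every large prime $p$ there is a homomorphism $R_0\to k=\overline{\mathbb F}_p$ over which the fibre of $\cU\cap\cG$ is nonempty. Since $\widehat A_k$ is irreducible, we can choose a point of $\cU_k$ which also lies in the open set that Lemma \ref{lem:upper} provides for $\cF=a_*\omega_{Y_k}$ and $h=\chi$. This point comes from a homomorphism $R\to k$. Specializing along it, and keeping the same notation, we have
\begin{equation}\label{eq:upper}
\dim_k\Hom_{\cO_A}(F_*L,a_*\omega_Y)\le p^g\chi .
\end{equation}

Since $C$ kills exact forms, we have for all $i$, $b$ and $\nu$ that
$$
C\circ s_i\circ\nabla^b=C\circ(s_i+d\circ r_{i,\nu})\circ\nabla^b .
$$
The right hand side sends sections of $L$ over an open set $U'\subset U_\nu$ meeting $X$ to regular forms on $a^{-1}(U')$. The sets $U_\nu$ cover $X$, so each map $C\circ s_i\circ\nabla^b$ defines an $\cO_A$-linear map $F_*L\to a_*\omega_Y$. By Proposition \ref{prop:indep} and (\ref{eq:upper}) we find
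$$
\delta\cdot\#I_p\le p^g\chi .
$$
The numbers $\delta$, $\chi$ and $\kappa$ do not depend on $p$. Letting $p\to\infty$ and using (\ref{eq:count}), we obtain $\delta\le(n+1)!\,\chi$.
\end{proof}

\begin{rem}
We have not classified the cases of equality in Theorem \ref{thm:abelian}. They are not confined to divisors, since every smooth curve in an abelian variety gives equality. Also, the proof needs the invariant vector fields of an ambient group, and it says nothing when $\Omega^1_Y$ is only assumed to be nef. In that generality even the inequality $\chi(\omega_Y)\ge0$ is conjectural, see \cite{AMW}. One may ask whether Corollary \ref{cor:chern} holds there as well.
\end{rem}

\end{document}
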